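\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[body={17cm,22cm}]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\disc}{disc}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\oo{{\mathfrak o}}
\def\NN{{\mathbf N}}
\def\TT{{\mathbf T}}
\def\ov{\overline}

\begin{document}

\title[Cubic polynomials represented by binary quadratic forms]
{Strong approximation for cubic polynomials represented by binary quadratic forms}
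\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Let $F$ be a number field, $S$ a finite set of places of $F$, and $X$ an $F$-variety which has an adelic point. \emph{Strong approximation off $S$} is the statement that $X(F)$ is dense in the space $X(\A_F^S)$ of adelic points with the components in $S$ left out. When it holds, a model of $X$ has an $S$-integral point as soon as it has one everywhere locally. Colliot-Th\'el\`ene and Xu \cite{CTX1} showed how the Brauer group may obstruct this property, and proved that there is no other obstruction for many homogeneous spaces.

In \cite{CTX2} they went beyond homogeneous spaces and treated the equation
$$q(x_1,\dots,x_n)=p(t),$$
where $p$ is a polynomial and $q$ is a quadratic form of rank $n\geq 3$, isotropic at some place of $S$. Colliot-Th\'el\`ene and Harari \cite{CTH} extended their results to one-parameter families of homogeneous spaces. Both papers rest on strong approximation for a simply connected group acting on the fibres of~$t$.

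For $n=2$ there is no such group. The smooth fibres of the surface
\begin{equation}\label{main}
q(x,y)=p(t)
\end{equation}
are torsors under a torus, and the fibres above the roots of $p$ are in general not split. If $p$ has degree at most $2$, the surface is a quadric. For $p$ separable of degree at least $3$, the question of the existence and density of integral points is raised in the introduction of \cite{CTH}, where it is described as out of reach of all known techniques. Derenthal and Wei gave it a precise form \cite[Question 1.3]{DW}, after observing that bounded real components must be discarded.

For \emph{rational} points and $p$ of degree $3$ or $4$, the answer is given by the theorem of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer on Ch\^atelet surfaces \cite{CTSaSD}. For integral points, Gundlach \cite{Gu} and Mitankin \cite{Mi} obtained results under Schinzel's hypothesis, and Berg \cite{Be} studied the Brauer group. The published unconditional results concern special polynomials. Hooley \cite{Ho} showed that three given translates of an integer are infinitely often all sums of two squares. Iyer \cite{Iy} treated certain monic irreducible cubics. Grechuk and Agbanwa \cite{GA} produce infinitely many solutions out of a suitable given one.

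The present paper answers the question for polynomials of degree $3$, unconditionally and over any number field. Let $q$ be a binary form which is anisotropic over $F$, let $p$ be a separable cubic, and let $X$ be the surface (\ref{main}). We prove:

\smallskip

\emph{If $p$ is irreducible, then $X$ satisfies strong approximation with Brauer--Manin obstruction off any nonempty set $S$. If moreover $\disc(p)\disc(q)$ is not a square, then $X$ satisfies strong approximation off $S$.}

\smallskip

\emph{For arbitrary $p$, a relatively compact open subset of $X(\A_F^S)$ contains a Zariski dense set of rational points if and only if this is allowed by the Brauer--Manin condition together with an explicit unboundedness condition at one place of $S$.}

\smallskip

No isotropy assumption is made, and $q$ may be definite. For instance, an irreducible cubic $p\in\Z[t]$ which takes a value of the form $x^2+y^2$ over each ring $\Z_\ell$ is a sum of two squares for infinitely many integers $t$.

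Descent leads to the equation $t-\theta=\lambda N(z)$, where $\theta$ is a root of $p$ and $N$ is a quadratic norm. It defines an intersection $W$ of two affine quadrics in six variables. This is not a cone, unlike the varieties studied by Wei, Xu and Zhu \cite{WXZ}, and it need not receive any nonconstant map from the affine line. We start from a rational point of $W$ and remove its denominators one prime at a time, by moving it along Pell conics. Such conics have long been used to multiply integral points which are already known \cite{Beu,HT}. To \emph{create} an integral point one must control a unit $\ell$-adically, and this is hard when the quadratic field varies. We construct, through the given point, a one-parameter family of conics attached to one and the same quadratic field. Only their conductor varies, and it is a quartic polynomial in the parameter. Degree four is the largest degree for which our argument, based on Dirichlet's box principle, controls the prime factors of the conductor.

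Here is the plan of the paper. Notation and two known results are collected in \S\ref{basic}.

The argument with units, which does not refer to $W$, is given in \S\ref{units}.

In \S\ref{algebra}, over any field of characteristic zero, we construct the families of conics and a parametrization of $W$. In \S\ref{arithW} we prove that $W$ satisfies strong approximation off $S$ exactly when it is noncompact at $S$ (Theorem \ref{thmW}).

The descent from $X$ to $W$ is carried out in \S\ref{descent}. The results stated above are Theorems \ref{thmX} and \ref{thmirr} and Corollary \ref{corZ} in \S\ref{arithX}.

Two examples are given in \S\ref{examples}. In the first one there are infinitely many integral points, none of which belongs to a polynomial family. The second one shows that the unboundedness condition is needed.

\section{Basic definitions and properties}\label{basic}

Let $F$ be a number field and $\oo_F$ its ring of integers. For a place $v$, let $F_v$ be the completion, and let $|\cdot|_v$ be the absolute value normalized as the modulus of $F_v$, so that the product formula holds. If $v$ is finite, we also write $v$ for the normalized valuation, $\oo_v$ for the valuation ring and $\NN v$ for the order of the residue field. The height of $s\in F$ is $H(s)=\prod_v\max(1,|s|_v)$. We write $\A_F$ for the ad\`eles, and $\A_F^S$ for the ad\`eles without the components in $S$. For an $F$-algebra $K$ we put $K_v=K\otimes_FF_v$. The letter $\ell$ stands for a prime number.

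For an $F$-variety $X$ and a subgroup $B\subset\Br(X)$, let $X(\A_F)^B$ be the set of adelic points $\{M_v\}$ such that $\sum_v\inv_v\,b(M_v)=0$ for all $b\in B$. It contains $X(F)$.

\begin{definition}
Strong approximation off $S$, resp.\ strong approximation with Brauer--Manin obstruction off $S$, holds for $X$ if $X(F)$ is dense in the image of $X(\A_F)$, resp.\ of $X(\A_F)^{\Br(X)}$, in $X(\A_F^S)$.
\end{definition}

The next lemma is the projective version of a result of Cao and Xu \cite{CX} and of Wei \cite{Wei}.

\begin{lem}\label{codim2}
Let ${\bf Z}\subset{\bf P}^n_{\Z}$ be a closed subset whose generic fibre $Z$ has codimension at least~$2$. For any large enough finite set $T_0$ of places of $\Q$, the points of ${\bf P}^n(\Q)$ whose reduction modulo every $\ell\notin T_0$ lies outside ${\bf Z}$ are dense in $\prod_{v\in T_0}{\bf P}^n(\Q_v)$.
\end{lem}

\begin{proof}
A rational point outside $Z$ reduces outside ${\bf Z}$ for almost all $\ell$. We may thus assume that ${\bf P}^n({\mathbb F}_\ell)\not\subset{\bf Z}$ for $\ell\notin T_0$. Choose a rational point $M\notin Z$ in a given nonempty open subset of the product. Let $T_1$ be the finite set of primes $\ell\notin T_0$ at which $M$ reduces into ${\bf Z}$. The cone over $Z$ with vertex $M$ is a proper closed subset. By weak approximation there is a rational point $M'\neq M$ outside this cone which reduces outside ${\bf Z}$ at each prime of $T_1$. The line $MM'$ misses $Z$, so its closure meets ${\bf Z}$ only above a finite set $T_2$ of primes. Take a rational point of this line which is close to $M'$ at $T_1$, and close to $M$ at $T_0\cup(T_2\setminus T_1)$.
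\end{proof}

We shall use Roth's theorem in the form due to Ridout and Lang \cite[Thm.~6.2.3]{BG}.

\begin{thm}\label{roth}
Let $T$ be a finite set of places of $F$. For $v\in T$, let $\alpha_v\in\ov{F_v}$ be algebraic over $F$. If $\kappa>2$, then
$\prod_{v\in T}\min(1,|s-\alpha_v|_v)> H(s)^{-\kappa}$
for all but finitely many $s\in F$. \qed
\end{thm}

\section{Units and the values of a quartic polynomial}\label{units}

Let $\varepsilon$ be a unit of infinite order and of norm one in a quadratic extension. Its powers fill a subgroup of bounded index of the norm one units modulo $\ell^j$, when the ground field is $\Q$. This fact underlies Dirichlet's construction of orders with small class number. We need a variant in which the power of $\varepsilon$ must also be congruent to $1$ modulo the other prime factors of a value $g(s)$. For a different use of the order of a unit modulo the prime factors of a polynomial value, see Cao and Huang \cite{CH}.

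The first lemma is a congruence argument in the manner of Sierpi\'nski.

\begin{lem}\label{noprimes}
Let $\ell$ be a prime and $C\geq1$ an integer. There are infinitely many $J\geq 1$ for which no finite place $v$ of $F$ satisfies both $\NN v\equiv\pm1\pmod{\ell^J}$ and $\NN v\leq C\ell^J$.
\end{lem}

\begin{proof}
The integer $\Pi=\prod_{k=1}^{C}(k^2\ell^4-1)$ is prime to $\ell$. Let $J\geq2$ satisfy $\ell^J\equiv\ell^2\pmod\Pi$. A place as in the statement has $\NN v=k\ell^J\pm1$ with $1\leq k\leq C$. Then $\NN v$ is divisible by $k\ell^2\pm1>1$, so $v$ is one of the finitely many places dividing $\Pi$. For large $J$ this contradicts $\NN v\geq\ell^J-1$.
\end{proof}

For a polynomial $g\in F[s]$ of degree $4$, put
$$\delta_v(s)=|g(s)|_v\,/\max(1,|s|_v)^4.$$
This function is bounded above for each $v$, and is at most $1$ for almost all $v$. If $s\in F$ and $g(s)\neq0$, then
\begin{equation}\label{product}
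\prod_v\delta_v(s)=H(s)^{-4}.
\end{equation}

\begin{lem}\label{dirichlet}
Let $w$ be a place of $F$ with $F_w=\Q_\ell$. Let $g\in F[s]$ have degree $4$, and let $\alpha\in\Z_\ell$ be a root of $g$ which is not in $F$. Let $c\in\Z$. There is a sequence of elements $s\in F$ with $g(s)\neq0$, along which $j=w(s-\alpha)$ tends to infinity, such that:

(a) no finite place $v\nmid\ell$ with $\delta_v(s)<1$ satisfies $\NN v\equiv\pm1\pmod{\ell^{j+c}}$;

(b) for each place $v\neq w$ above $\ell$, one has $\delta_v(s)\gg\ell^{-j/2}$.
\end{lem}

\begin{proof}
Let $J$ be a large integer. No implied constant below depends on $J$. The number of elements of $\oo_F$ all of whose conjugates have modulus at most $Y$ is $\gg Y^{[F:\Q]}$. By the box principle there is a nonzero pair $(\mu,\nu)\in\oo_F^2$ with
$$w(\mu-\alpha\nu)\geq J,\qquad \prod_{v\mid\infty}\max(|\mu|_v,|\nu|_v)\ll\ell^{J/2}.$$
The norms of $\mu$ and $\nu$ are $O(\ell^{J/2})$. Hence $\nu\neq0$, and $i=w(\nu)$ is at most $J/2+O(1)$. Thus $w(\mu)\geq i$, and $s=\mu/\nu$ satisfies
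\begin{equation}\label{sizes}
H(s)\ll\ell^{J/2-i},\qquad j\geq J-i .
\end{equation}
So $j$ tends to infinity with $J$. Since $s\neq\alpha$, we have $g(s)\neq0$ for large $J$. Moreover $\delta_w(s)\ll\ell^{-j}$.

Suppose that $v$ violates (a). Then $\delta_v(s)\leq1/\NN v$, so that (\ref{product}) and (\ref{sizes}) give
$$\NN v\ll H(s)^4\ell^{-j}\ll\ell^{J-3i}.$$
The congruence gives $\ell^{J-i+c}\leq\NN v+1$. Hence $i\leq i_0$, for an integer $i_0$ independent of $J$. Put $J'=J-i_0+c$. Then $\NN v\equiv\pm1\pmod{\ell^{J'}}$ and $\NN v\leq C\ell^{J'}$, with $C$ independent of $J$. By Lemma \ref{noprimes} this is impossible for infinitely many $J$. We keep only these values of $J$.

Let $v\neq w$ lie above $\ell$, and let $\alpha'\in\ov{F_v}$ be a root of $g$. By (\ref{sizes}) we have $H(s)\ll\ell^{j/2}$. For large $J$, Theorem \ref{roth} gives
$$\ell^{-j}\min(1,|s-\alpha'|_v)> H(s)^{-9/4}\gg\ell^{-9j/8}.$$
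Therefore $|s-\alpha'|_v/\max(1,|s|_v)\gg\min(1,|s-\alpha'|_v)\gg\ell^{-j/8}$. Multiplying over the four roots gives (b).
\end{proof}

\begin{prop}\label{pell}
Let $v_0\neq w$ be places of $F$, with $F_w=\Q_\ell$. Let $D\in F^\times$ be a square in $F_{v_0}$ but not in $F$. Let $V$ be a finite dimensional $F$-vector space, $e\in V[s]$ a polynomial of degree at most $4$, and $g\in F[s]$ a polynomial of degree $4$ with a simple root $\alpha\in F_w\setminus F$. Let $\beta\in F_w^\times$, and let ${\bf e}\in V\otimes\A_F^{v_0}$ have component $\beta e(\alpha)$ at $w$ and $0$ elsewhere.

Then every neighbourhood of $(1,{\bf e})$ in $(F\oplus V)\otimes\A_F^{v_0}$ contains a point
\begin{equation}\label{pair}
\bigl(x,\ y\,e(s)/g(s)\bigr)\qquad\text{with }\ x,y,s\in F,\quad x^2-Dy^2=1,\quad g(s)\neq0 .
\end{equation}
\end{prop}

\begin{proof}
After rescaling $s$ we may assume $\alpha\in\Z_\ell$. Fix a basis of $V$. We may assume that the neighbourhood is given by open conditions at the places of $T\setminus\{v_0\}$ and by integrality outside $T$. Here $T$ is a finite set containing $v_0$, the archimedean places, the places dividing $2\ell$, and those at which $D$ is not a unit or a coefficient of $e$ is not integral.

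\smallskip

\emph{Choice of the unit.} Let $G$ be the torus of elements $x+y\sqrt D$ of norm $1$. Let $\Gamma\subset G(F)$ consist of the elements which are units at all finite places not above $v_0$. Let $G_\infty$ be the product of the $G(F_v)$ over the archimedean places $v\neq v_0$. Since $G$ is anisotropic, the unit theorem says that $\Gamma$ is discrete and cocompact in $G(F_{v_0})\times G_\infty$. The group $G(F_{v_0})\simeq F_{v_0}^\times$ is not compact, so infinitely many elements of $\Gamma$ map into some compact subset of $G_\infty$. Taking quotients, we see that infinitely many map into any given neighbourhood of $1$. The closure $\ov\Gamma$ of the image of $\Gamma$ in $G_\infty$ is a Lie group, so its identity component $\ov\Gamma{}^0$ is open in it. We may therefore fix $\varepsilon\in\Gamma$ of infinite order whose image lies in $\ov\Gamma{}^0$.

Replacing $\varepsilon$ by a power, we assume that $\varepsilon\equiv1\pmod{\ell^2}$ above each place $v\neq v_0$ dividing $\ell$. At these places $\varepsilon^k=\exp(k\log\varepsilon)$. Write $\varepsilon^k=x_k+y_k\sqrt D$, and write $\log\varepsilon=\rho\sqrt D$ above $w$. Then $\rho\in\Q_\ell^\times$, and
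\begin{equation}\label{log}
|x_k-1|_v,\ |y_k|_v\ll|k|_v\quad(v\mid\ell,\ v\neq v_0),\qquad
y_k/k\to\rho\ \text{ in $F_w$ as $k\to0$ in $\Z_\ell$.}
\end{equation}

\smallskip

\emph{The finite places.} Since $\alpha$ is a simple root, there is an integer $c$ such that $\kappa(s)=\beta g(s)/\rho\in\Q_\ell$ has valuation $w(s-\alpha)+c$ for $s$ near $\alpha$. Let $s$ run through the sequence given by Lemma \ref{dirichlet} for this $c$. Let $\Sigma(s)$ be the finite set of finite places $v\neq v_0$, not dividing $\ell$, which lie in $T$ or satisfy $\delta_v(s)<1$. For large $j$, no $v\in\Sigma(s)$ has $\NN v\equiv\pm1\pmod{\ell^{j+c}}$. Hence $\ell^{j+c+1}$ does not divide $(\NN v)^2-1$.

For $v\in\Sigma(s)$, the unit group of $F(\sqrt D)_v$ is the product of a group killed by $(\NN v)^2-1$ and a pro-$\ell'$ group, for a prime $\ell'\neq\ell$. So there is an integer $m$ prime to $\ell$, depending on $s$, with the following property: for every multiple $k$ of $m\ell^{j+c}$, the unit $\varepsilon^k$ is so close to $1$ at the places of $\Sigma(s)$ that the point
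$$\bigl(x_k,\ y_k\,e(s)/g(s)\bigr)$$
satisfies the required conditions there. Since $m\ell^{j+c}\Z$ is dense in $\ell^{j+c}\Z_\ell$, we may choose such a $k$ with $k/\kappa(s)\equiv1\pmod{\ell^j}$.

At $v\notin T\cup\Sigma(s)$ the point is integral, because $\delta_v(s)\geq1$. Now let $j$ tend to infinity, and use (\ref{log}). At $w$ we have $y_k/g(s)\to\beta$, so the point tends to $(1,\beta e(\alpha))$. At a place $v\neq v_0,w$ above $\ell$ it tends to $(1,0)$, since
$$|y_k\,e(s)/g(s)|_v\ll\ell^{-j}\,\delta_v(s)^{-1}\ll\ell^{-j/2}.$$
Thus for large $j$ all the conditions at finite places are met. We fix such $s$ and $k$.

\smallskip

\emph{The archimedean places.} The conditions at the finite places still hold when $\varepsilon^k$ is replaced by any element of $\varepsilon^k\Gamma'$, for a suitable subgroup $\Gamma'$ of finite index in $\Gamma$. The closure of the image of $\Gamma'$ has finite index in $\ov\Gamma$. It thus contains $\ov\Gamma{}^0$, and hence the image of $\varepsilon^{-k}$. So $\varepsilon^k\Gamma'$ contains elements $x+y\sqrt D$ arbitrarily close to $1$ in $G_\infty$. They give the point (\ref{pair}).
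\end{proof}

\section{Algebra of the equation $t-\theta=\lambda N(z)$}\label{algebra}

Let $k$ be a field of characteristic zero, $a\in k^\times$, and $P\in k[t]$ a monic separable cubic. Put
$$E=k[x]/(x^2-a),\qquad K=k[t]/(P),\qquad L=K\otimes_kE .$$
Let $\sqrt a\in E$ be the class of $x$, and $\theta\in K$ the class of $t$. Let $z\mapsto\ov z$ be the involution of $L/K$ and of $E/k$, and put $N(z)=z\ov z$. For $z\in L$, write
$$z=c_0(z)+c_1(z)\theta+c_2(z)\theta^2,\qquad c_i(z)\in E .$$
When computing over an algebraic closure $\ov k$, we regard $z$ and $\ov z$ as independent elements of $K\otimes\ov k$.

For $\lambda\in K^\times$, let $W=W_\lambda\subset{\bf A}^1_k\times R_{L/k}{\bf A}^1$ be defined by
$$t-\theta=\lambda N(z),$$
and let $W^\circ$ be the open set $P(t)\neq0$. Over $\ov k$ the equations take the form $t-\theta_i=z_iz_i'$ for $i=1,2,3$, with distinct $\theta_i$. So $W$ is smooth and geometrically integral, of dimension $4$.

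In this section we fix a point $M=(t_0,z_0)\in W^\circ(k)$. Replace $t$ and $\theta$ by $t-t_0$ and $\theta-t_0$. Then
$$P=t^3+p_2t^2+p_1t+p_0,\qquad p_0\neq0,\qquad \lambda N(z_0)=-\theta .$$
The substitution $z=z_0\omega/\theta$ turns the equation into $N(\omega)=\theta^2-t\theta$. Thus $W$ is given by
\begin{equation}\label{normal}
c_0(N\omega)=0,\qquad c_2(N\omega)=1,
\end{equation}
and $M$ is the point $\omega=\theta$. We call these the \emph{coordinates centred at $M$}.

\medskip

On the $4$-dimensional space $V=k\oplus\sqrt a\,K\subset L$, consider the quadratic forms
$$Q_1(e)=c_0(Ne),\qquad Q_2(e)=-c_2(Ne).$$
We write $Q_i(e,e')$ for the symmetric bilinear form with $Q_i(e,e)=Q_i(e)$. If $x\in k$ and $e=u+\sqrt a\,\zeta\in V$, then $N(x\theta+e)=x^2\theta^2+2xu\theta+N(e)$. Hence
\begin{equation}\label{conics}
x\theta+e\in W\iff Q_1(e)=0\ \text{ and }\ x^2-Q_2(e)=1 .
\end{equation}
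Write $\zeta=m(\theta^2+p_2\theta)+b\theta+n$. In the coordinates $(u,m,b,n)$ one finds
\begin{equation}\label{forms}
Q_1=u^2-a(n^2-2p_0bm-p_0p_2m^2),\qquad Q_2=a(b^2+2mn-p_1m^2).
\end{equation}
The form $Q_1$ is nondegenerate. At $(0,0,1,0)$ we have $Q_1=0$ and $Q_2=a$.

\begin{lem}\label{square}
If $\lambda\in k^\times N(L^\times)$, there is $e\in V$ with $Q_1(e)=0$ and $Q_2(e)\in k^{\times2}$.
\end{lem}

\begin{proof}
Let $Y$ be the variety of invertible elements $\omega$ of $L$ such that $N(\omega)$ is a scalar multiple of $\theta$. It is a torsor under a torus, and by assumption it has a $k$-point. So $Y(k)$ is Zariski dense. The function $N(c_2(\omega))$ is not identically zero on $Y$. Neither is
$$h(\omega)=c_1(\omega)c_2(\ov\omega)-c_2(\omega)c_1(\ov\omega),$$
whose value at the geometric point $(\omega,\ov\omega)=(\theta-\tau,\ \theta/(\theta-\tau))$ is $-\tau/P(\tau)$. Choose $\omega\in Y(k)$ at which neither function vanishes, and multiply it by $\sqrt a/c_2(\omega)$. We then have $c_2(\omega)=\sqrt a$, so $\omega=f\theta+e$ with $f\in k$ and $e\in V$. Since $h(\omega)=-2f\sqrt a$, we have $f\neq0$. The condition $N(\omega)\in k\theta$ says that $Q_1(e)=0$ and $Q_2(e)=f^2$.
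\end{proof}

Let $\mathcal T$ be the variety of pairs $(e_0,d_0)\in V\times V$ such that
$$Q_1(e_0)=Q_1(e_0,d_0)=Q_2(e_0,d_0)=0,\qquad Q_2(e_0)\neq0,\qquad Q_1(d_0)\neq0 .$$
Suppose that $Q_1(e_0)=0$ and $Q_2(e_0)\neq0$. The two linear conditions on $d_0$ then define a complement to $e_0$ in its $Q_1$-orthogonal, and $Q_1$ is nondegenerate on this plane. So every such $e_0$ lifts to $\mathcal T(k)$, and $\mathcal T$ is open in a vector bundle over an open part of the cone $Q_1=0$. In particular $\mathcal T$ is smooth and $k$-rational.

To a point of $\mathcal T(k)$ we attach
$$D=Q_2(e_0),\qquad\sigma=Q_2(d_0)/Q_1(d_0),\qquad\varphi=Q_2-\sigma Q_1,$$
and the subscheme $C\subset{\bf P}(V)$ defined by $\varphi(d)=\varphi(e_0,d)=0$.

\begin{lem}\label{curve}
If $\varphi$ is nondegenerate, then $C$ is a smooth conic with a $k$-point. For any vector $d$ on the cone over $C$, the vector
$e=Q_1(d)\,e_0-2Q_1(e_0,d)\,d$
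satisfies
$$Q_1(e)=0,\qquad Q_2(e)=D\,Q_1(d)^2 .$$
\end{lem}

\begin{proof}
Since $\varphi(e_0)=D\neq0$, the form $\varphi$ is nondegenerate on the $\varphi$-orthogonal of $e_0$. The point $d_0$ lies on $C$. Expanding gives $Q_1(e)=0$, and then $Q_2(e)=\varphi(e)=Q_1(d)^2\varphi(e_0)$.
\end{proof}

The next lemma will allow us to place a zero of $Q_1$ on $C$ near a prescribed direction.

\begin{lem}\label{direction}
Assume $a=\gamma^2$ with $\gamma\in k$, and let $\eta=\gamma+\sqrt a\in V$. Then $Q_1(\eta)=Q_2(\eta)=0$. The function $\sigma$ is not constant on $\mathcal T$. There is a point $(e_0,d_0)\in\mathcal T(k)$ with
$$\sigma=0,\qquad Q_2(e_0,\eta)=0,\qquad Q_1(e_0,\eta)\neq0,$$
such that the linear forms $Q_1(\eta,\cdot)$, $Q_2(\eta,\cdot)$ and $Q_2(e_0,\cdot)$ are independent.
\end{lem}

\begin{proof}
We have $N(\eta)=0$, and $\eta=(\gamma,0,0,1)$ in the coordinates of (\ref{forms}). Choose $\tau\in k$ with $\tau P(\tau)\neq0$. For $r\in k$ put
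$$e_0=(\gamma\tau,\,0,\,1,\,-\tau),\qquad d_0=\bigl(-\gamma(r+2p_0/\tau),\ 2,\ 2\tau,\ r\bigr).$$
Then $Q_1(e_0)=0$, $Q_2(e_0)=a$, and
$$\begin{array}{ll}
Q_1(e_0,\cdot)=\gamma\tau u+a\tau n+ap_0m,\qquad& Q_2(e_0,\cdot)=a(b-\tau m),\\[2pt]
Q_1(\eta,\cdot)=\gamma u-an,& Q_2(\eta,\cdot)=am .
\end{array}$$
The first two forms vanish at $d_0$, and at $\eta$ they take the values $2a\tau$ and $0$. The last three are independent. We have $Q_2(d_0)=4a(\tau^2+r-p_1)$, which vanishes only for $r=p_1-\tau^2$. For this value, $Q_1(d_0)=4ap_0P(\tau)/\tau^2\neq0$. All the assertions follow.
\end{proof}

We shall also need an explicit parametrization of $W$. The rationality of such varieties is a theme of \cite{CTSaSD}; what matters here is the shape of the denominator. For $\xi\in L$ and $i=0,2$, put $\alpha_i=c_i(\theta\xi)\in E$ and $\nu_i=c_i(N\xi)\in k$. Define
$$\Delta=\ov\alpha_0\alpha_2-\alpha_0\ov\alpha_2,\qquad\Theta=\nu_2\alpha_0-\nu_0\alpha_2,\qquad
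\Psi=\ov\Theta\cdot N_{L/E}(\ov\Theta\theta+\ov\Delta\,\ov\xi).$$
These are homogeneous polynomials on the $k$-vector space $L$, with values in $E$. Where $\Theta(\xi)$ is invertible, put
$$\psi(\xi)=\theta+\xi\,\Delta(\xi)/\Theta(\xi).$$
This does not change when $\xi$ is multiplied by an element of $k^\times$.

\begin{lem}\label{param}
(i) The map $\psi$ takes its values in $W$. For $\omega$ in a dense open set of $W$, it is defined at $\omega-\theta$, and $\psi(\omega-\theta)=\omega$.

(ii) Over $\ov k$, the polynomial $\Theta(\xi,\ov\xi)$ is irreducible and does not divide $\Psi$.
\end{lem}

\begin{proof}
(i) For $\kappa\in E$, the element $\theta+\kappa\xi$ lies in $W$ if and only if
$$\kappa\alpha_i+\ov\kappa\,\ov\alpha_i+\kappa\ov\kappa\,\nu_i=0\qquad(i=0,2).$$
For $\kappa=\Delta/\Theta$ this follows from $\ov\Delta=-\Delta$ and from the identities $\alpha_i\ov\Theta-\ov\alpha_i\Theta=\nu_i\Delta$. If $\xi=\omega-\theta$ with $\omega\in W$, then $\nu_i=-\alpha_i-\ov\alpha_i$, whence $\Theta=\Delta$. At the geometric point $(\omega,\ov\omega)=(1,\theta^2)$ of $W$ one finds $\Delta=p_0\neq0$.

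(ii) The polynomial $\Theta$ is a linear form in $\ov\xi$. If it were reducible, it would have a nonconstant factor depending on $\xi$ alone. Put $m_i=c_2(\theta^i\xi)$, so that $m_{-1},m_0,m_1$ are coordinates for $\xi$. Since $c_0(\theta^i\xi)=-p_0m_{i-1}$, we have
$$\Theta(\xi,1)=p_0(m_{-1}m_1-m_0^2),\qquad\Theta(\xi,\theta^2)=p_0(m_1^2-m_0m_2).$$
The first form is irreducible. The second one is not proportional to it, because it contains the monomial $m_1^2$. Hence $\Theta$ is irreducible.

Let $\tau\in k^\times$ satisfy $\tau p_2+1\neq0$, and take $\xi=1/(\tau\theta)$ and $\ov\xi=\tau\theta^2-\theta$. Then $\nu_2=\alpha_2=0$, $\alpha_0=-\nu_0=1/\tau$ and $\ov\alpha_2=-(\tau p_2+1)$. So $\Theta=0$, while $\ov\Theta=\ov\Delta=\ov\alpha_2/\tau\neq0$ and $\ov\Theta\theta+\ov\Delta\,\ov\xi=\ov\alpha_2\theta^2$ is invertible. Thus $\Psi\neq0$ at this point.
\end{proof}

\section{Arithmetic of the equation $t-\theta=\lambda N(z)$}\label{arithW}

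We keep the notation $E,K,L,W$ of \S\ref{algebra}. The ground field is now a number field $F$, and $a$ is not a square in $F$.

\begin{lem}\label{compact}
The space $W(F_v)$ is noncompact if and only if $\lambda\in F_v^\times N(L_v^\times)$.
\end{lem}

\begin{proof}
For $|t|_v$ large, $1-\theta/t$ is a square in $K_v$. Such a $t$ therefore comes from $W(F_v)$ if and only if $\lambda\in t\,N(L_v^\times)$. So $t$ is unbounded on $W(F_v)$ if and only if $\lambda\in F_v^\times N(L_v^\times)$.

If $a$ is a square in some factor of $K_v$, then either $E_v$ is split or $K_v\simeq F_v\times E_v$. In both cases $F_v^\times N(L_v^\times)=K_v^\times$. In all other cases the map $N:L_v\to K_v$ is proper, so $W(F_v)$ is compact as soon as $t$ is bounded on it.
\end{proof}

\begin{lem}\label{good}
Let $v$ be a finite place, unramified in $E$, at which $P$ has integral coefficients and unit discriminant. If $t\in F_v$ and $P(t)\in N(E_v^\times)$, then $t-\theta\in N(L_v^\times)$.
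\end{lem}

\begin{proof}
We may assume that $v$ is inert in $E$, so that $v(P(t))$ is even. It is enough to show that each component of $t-\theta$ has even valuation. If $v(t)<0$, each has valuation $v(t)=v(P(t))/3$. If $v(t)\geq0$, at most one component is not a unit. It then lies in a factor $F_v$ of $K_v$, and its valuation is $v(P(t))$.
\end{proof}

The following proposition is a known consequence of \cite{CTSaSD}.

\begin{prop}\label{hasse}
If $W(F_v)\neq\emptyset$ for all $v$, then $W^\circ(F)\neq\emptyset$.
\end{prop}

\begin{proof}
Let $c=N_{K/F}(\lambda)^{-1}$. The formula $x+y\sqrt a=N_{L/E}(z)$ maps $W$ to the surface $x^2-ay^2=cP(t)$. A smooth compactification $Y$ of this surface is a Ch\^atelet surface. By \cite[Thm.~8.11]{CTSaSD}, $Y(F)$ is dense in $Y(\A_F)^{\Br(Y)}$. Every element of $\Br(Y)$ is the sum of a constant and of some of the classes $(a,P_i(t))$, where the $P_i$ are the monic irreducible factors of $P$ \cite[\S7.1]{Sk}. These classes become constant on $W^\circ$.

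Choose $(t_v,z_v)\in W^\circ(F_v)$ for each $v$. The image of this family lies in $Y(\A_F)^{\Br(Y)}$. Let $T$ be a finite set of places outside which Lemma \ref{good} applies and $\lambda$ is a unit. We obtain $t\in F$ with $cP(t)\in N(E^\times)$, close to $t_v$ for $v\in T$. Then $(t-\theta)/\lambda$ is a norm from $L_v$ for $v\in T$ by continuity, and for $v\notin T$ by Lemma \ref{good}. By Hasse's norm theorem it lies in $N(L^\times)$.
\end{proof}

Let us call a finite place $w$ of $F$ \emph{special} if $F_w=\Q_\ell$ for some $\ell$ and $w$ splits in $E$. At such a place $L_w=K_w\times K_w$, and we write $z=(z',z'')$, the two factors being taken in either order. The next proposition is the main step.

\begin{prop}\label{move}
Assume that $W(F_{v_0})$ is noncompact. Let $w\neq v_0$ be a special place. Let $M\in W^\circ(F)$, and let $M_w\in W(F_w)$ have the same coordinate $z''$ as $M$. Then the point of $W(\A_F^{v_0})$ with component $M_w$ at $w$ and $M$ elsewhere lies in the closure of $W(F)$.
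\end{prop}

\begin{proof}
Use the coordinates centred at $M$. Let $\gamma\in F_w$ be the first component of $\sqrt a$. The vector $\eta$ of Lemma \ref{direction} is $(2\gamma,0)\in K_w\times K_w$. At $M_w$ we have $\omega''=\theta$, hence $\omega'=\theta-t$. Thus $M_w=\theta+\beta_0\eta$ with $\beta_0\in F_w$, and we may assume $\beta_0\neq0$. It is enough to prove the statement with $M_w$ replaced by points $\theta+\beta_0\eta^*$ of $W(F_w)$, for a set of vectors $\eta^*$ which has $\eta$ in its closure.

Let $v_1\neq v_0,w$ be a place at which $a$ is not a square. By weak approximation on $\mathcal T$, we choose $(e_0,d_0)\in\mathcal T(F)$ with the following properties.

\smallskip

$\bullet$ $D=Q_2(e_0)$ is a square in $F_{v_0}$. This is possible by Lemmas \ref{compact} and \ref{square}.

$\bullet$ $e_0$ is close to $(0,0,1,0)$ at $v_1$, so that $D$ is not a square in $F$.

$\bullet$ At $w$, the pair is very close to the one given by Lemma \ref{direction}.

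$\bullet$ $\varphi$ is nondegenerate. This is a nonempty Zariski open condition, since $Q_1$ is nondegenerate and $\sigma$ is not constant.

\smallskip

By Lemma \ref{direction} and the implicit function theorem, the system
$$Q_1(d)=Q_2(d)=\varphi(e_0,d)=0$$
has a solution $\eta^*\in V\otimes F_w$, as close to $\eta$ as we wish, at which the three differentials are independent and $Q_1(e_0,\eta^*)\neq0$. Thus $\eta^*$ defines a point of $C(F_w)$ at which $Q_1$ has a simple zero.

Parametrize the conic $C$ over $F$ by a quadratic polynomial $d(s)\in V[s]$, in such a way that $s=\infty$ is not a zero of $Q_1$. Put
$$g(s)=Q_1(d(s)),\qquad e(s)=g(s)\,e_0-2Q_1(e_0,d(s))\,d(s).$$
Then $g$ has degree $4$, and $e$ has degree at most $4$. The parameter $\alpha\in F_w$ of $\eta^*$ is a simple root of $g$, and $e(\alpha)$ is a nonzero multiple of $\eta^*$. Define $\beta\in F_w^\times$ by $\beta e(\alpha)=\beta_0\eta^*$. By Lemma \ref{curve} we have $Q_1(e(s))=0$ and $Q_2(e(s))=Dg(s)^2$.

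If $\alpha\in F$, then by (\ref{conics}) the line through $\theta$ with direction $e(\alpha)$ lies in $W$. It is defined over $F$, and we conclude by strong approximation for the affine line.

If $\alpha\notin F$, we apply Proposition \ref{pell}. By (\ref{conics}), each point (\ref{pair}) gives a point
$$x\theta+y\,e(s)/g(s)\in W(F).$$
These points come arbitrarily close to the adelic point with component $\theta+\beta_0\eta^*$ at $w$ and $\theta$ elsewhere.
\end{proof}

It remains to find rational points whose denominators are all of the kind which Proposition \ref{move} can remove.

\begin{prop}\label{start}
Use coordinates centred at a point of $W^\circ(F)$. Let $T$ be the set of places of $F$ above a large enough finite set $T_0$ of places of $\Q$. For $v\in T$, let $U_v\subset W(F_v)$ be a nonempty open set. There is a point $\omega\in W(F)$, lying in each $U_v$, such that for each $v\notin T$ one of the following holds:

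(a) $\omega$ lies in $\oo_v[\theta,\sqrt a]$;

(b) $v$ is special, and one of the two components of $\omega\in K_v\times K_v$ is a unit of $\oo_v[\theta]$.
\end{prop}

\begin{proof}
Choose a basis of $L$ over $\Q$, and let $\xi_0,\dots,\xi_n$ be the coordinates of $\xi\in L$. Then $\Delta$, $\Theta$ and $\Psi$ become forms in $E[\xi_0,\dots,\xi_n]$. Let $\Theta^*$ be the product of the conjugates of $\Theta$ over $\Q$ other than $\Theta$ itself, so that $\Theta\Theta^*=N_{E/\Q}(\Theta)$. One of these conjugates is $\ov\Theta$, which divides $\Psi$. The remaining ones belong to the other embeddings of $F$; after a linear change of coordinates over $\ov\Q$, they have no variable in common with $\Theta$. By Lemma \ref{param} (ii), the forms $\Theta$ and $\Theta^*\Psi$ are thus coprime.

After clearing denominators, the equations $\Theta=\Theta^*\Psi=0$ define a closed subset of ${\bf P}^n_{\oo_E}$. Let ${\bf Z}$ be its image in ${\bf P}^n_\Z$. We take $T_0$ so large that Lemma \ref{codim2} applies, and that outside $T_0$ the field $E$ is unramified over $\Q$, the basis lies in $\oo_v[\theta,\sqrt a]$, and $a$ and the coefficients of $P,\Delta,\Theta,\Theta^*$ are integral.

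For $v\in T$ choose $\omega_v\in U_v$ in the open set of Lemma \ref{param} (i). The elements $\omega_v-\theta$ define a point of $\prod_{v\in T_0}{\bf P}^n(\Q_v)$. By Lemma \ref{codim2} there is $\xi\in L$, with coprime integral coordinates, which reduces outside ${\bf Z}$ at every $\ell\notin T_0$, and such that $\omega=\psi(\xi)$ is defined and lies in each $U_v$.

Let $v\notin T$ lie above $\ell$. If $\Theta(\xi)$ is a unit above $v$, then (a) holds. Otherwise, let $\mathfrak P$ be a prime of $E$ above $v$ which divides $\Theta(\xi)$. Then $\Theta^*(\xi)$ and $\Psi(\xi)$ are units at $\mathfrak P$. The first fact says that $\Theta(\xi)$ and its norm to $\Q$ have the same valuation at $\mathfrak P$. This forces $\mathfrak P$ to have degree $1$ over $\ell$, so $v$ is special. The second fact implies that $\ov\omega=(\ov\Theta\theta+\ov\Delta\,\ov\xi)/\ov\Theta$ is a unit in $\oo_{\mathfrak P}[\theta]=\oo_v[\theta]$. This gives (b).
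\end{proof}

\begin{thm}\label{thmW}
Assume $W(\A_F)\neq\emptyset$, and let $S$ be a finite set of places of $F$. Strong approximation off $S$ holds for $W$ if and only if $\prod_{v\in S}W(F_v)$ is not compact.
\end{thm}

\begin{proof}
The set $W(F)$ is closed and discrete in $W(\A_F)$. If the product is compact, it is also closed and discrete in $W(\A_F^S)$, hence not dense.

For the converse we may assume $S=\{v_0\}$. By Proposition \ref{hasse} we may use coordinates centred at a rational point. Let ${\bf W}(\oo_v)$ be the set of solutions of (\ref{normal}) in $\oo_v[\theta,\sqrt a]$. We must find a rational point in
$$\prod_{v\in T\setminus\{v_0\}}U_v\times\prod_{v\notin T}{\bf W}(\oo_v),$$
where $T$ is as in Proposition \ref{start} and strictly contains $\{v_0\}$, and the $U_v$ are nonempty open subsets of $W^\circ(F_v)$.

For a special place $v\notin T$, let $U'_v\subset W(F_v)$ be the open set on which one of the two components of $\omega$ is a unit of $\oo_v[\theta]$. By Proposition \ref{start}, there is a finite set $\Sigma$ of special places outside $T$ for which the open set
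$$\mathcal U_\Sigma=\prod_{v\in T\setminus\{v_0\}}U_v\times\prod_{v\in\Sigma}U'_v\times\prod_{v\notin T\cup\Sigma}{\bf W}(\oo_v)$$
contains a rational point $M$. This point lies in $W^\circ(F)$. Let $w\in\Sigma$, and let $\omega''$ be a component of $M$ at $w$ which is a unit. The point $M_w=(\theta^2/\omega'',\,\omega'')$ lies in ${\bf W}(\oo_w)$. By Proposition \ref{move}, the set $\mathcal U_{\Sigma\setminus\{w\}}$ contains a rational point. By induction, so does $\mathcal U_\emptyset$.
\end{proof}

\begin{rem}
The curve $s\mapsto e(s)/g(s)$ lies on the surface $Q_1=0$, $Q_2=D$, whose closure is an intersection of two quadrics in ${\bf P}^4$. For $P$ of degree $4$, the same construction leads to an intersection of three quadrics in ${\bf P}^5$. We do not know how to treat that case.
\end{rem}

\section{Torsors and Brauer classes for the equation $q(x,y)=p(t)$}\label{descent}

Let $q$ be a binary quadratic form which is anisotropic over the number field $F$, and let $p\in F[t]$ be a separable cubic. After a linear change of the variables $x,y$ and division by a constant, the surface $X$ defined by (\ref{main}) has the equation
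\begin{equation}\label{eqX}
x^2-ay^2=c\,P(t).
\end{equation}
Here $c\in F^\times$, $P$ is the monic multiple of $p$, and $a$ is the discriminant of $q$, which is not a square. We use the notation of \S\ref{algebra}. The descent which follows is standard; compare \cite{CTSaSD} for rational points and \cite{DW} for integral points.

Let $\TT'$ be the torus of pairs $(\lambda,\mu)$ in $R_{K/F}{\bf G}_m\times R_{E/F}{\bf G}_m$ with $N_{K/F}(\lambda)=N(\mu)$. The map $z\mapsto(N(z),N_{L/E}(z))$ gives an exact sequence of tori
\begin{equation}\label{tori}
1\to\TT\to R_{L/F}{\bf G}_m\to\TT'\to1,
\end{equation}
in which $\TT$ has dimension $2$. Consider the pairs $(\lambda,\mu)\in K^\times\times E^\times$ with $c\,N_{K/F}(\lambda)=N(\mu)$, for example $(c,c^2)$. Each of them gives a morphism
$$f_{\lambda,\mu}:W_\lambda\to X,\qquad x+y\sqrt a=\mu\,N_{L/E}(z).$$
This is a torsor under $\TT$. Indeed, over $\ov F$ and above the open set $t\neq\theta_2,\theta_3$, the coordinates $z_2,z_3$ are arbitrary units and determine the others. By (\ref{tori}) and Hilbert's Theorem 90, $H^1(F,\TT)$ is a quotient of $\TT'(F)$. Twisting by a class in this group multiplies $(\lambda,\mu)$ by an element of $\TT'(F)$. So every twist of one of these torsors is again one of them.

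Let $\widehat\TT$ be the character group of $\TT$. Let $B\subset\Br(X)$ be the image of the finite group $H^1(F,\widehat\TT)$ under cup-product with the class of $f_{c,c^2}$. These are the only Brauer classes which we need. The whole Brauer group is studied in \cite{Be}.

\begin{prop}\label{brauer}
If $P$ is irreducible and $a\disc(P)$ is not a square in $F$, then $B=0$.
\end{prop}

\begin{proof}
Let $\Z'$ be the group $\Z$, with the Galois action through the character of $E/F$. There is an exact sequence
$$0\to\Z'\to{\rm Ind}_{K/F}\,\Z'\to\widehat\TT\to0 .$$
The groups $H^1(F,\Z')$ and $H^1(K,\Z')$ have order $2$, and restriction is an isomorphism between them since $[K:F]=3$. So $H^1(F,\widehat\TT)$ is the kernel of $H^2(F,\Z')\to H^2(K,\Z')$, which is killed by $3$. Over $F$ and over $K$, the $3$-torsion of $H^2(\cdot,\Z')$ is $H^1(\cdot,\Z'/3)$. A nonzero element of $H^1(F,\Z'/3)$ defines a cyclic cubic extension of $E$ which is Galois over $F$ with group $S_3$. If the element vanishes over $K$, this extension is $L$. Then $L$ is the Galois closure of $K$ and $E=F(\sqrt{\disc P})$, contrary to the assumption.
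\end{proof}

\begin{prop}\label{lift}
Every point of $X(\A_F)^B$ lies in $f_{\lambda,\mu}(W_\lambda(\A_F))$ for some pair $(\lambda,\mu)$.
\end{prop}

\begin{proof}
Let $\{M_v\}\in X(\A_F)^B$. The fibre of $f_{c,c^2}$ at $M_v$ defines a class in $H^1(F_v,\TT)$. By Lang's theorem and Hensel's lemma, this class is zero for almost all $v$. Tate--Nakayama duality gives the exact sequence
$$H^1(F,\TT)\to\bigoplus_vH^1(F_v,\TT)\to\Hom(H^1(F,\widehat\TT),\Q/\Z).$$
By assumption, our family of classes maps to zero on the right. It thus comes from $H^1(F,\TT)$, and each $M_v$ lifts to the corresponding twist. Lang's theorem again shows that the lifts may be chosen integral for almost all $v$.
\end{proof}

\section{Arithmetic of the equation $q(x,y)=p(t)$}\label{arithX}

We keep the notation and assumptions of \S\ref{descent}.

\begin{definition}\label{plus}
For a place $v$, let $X(F_v)^+$ be the set of points of $X(F_v)$ with $P(t)\neq0$ such that $c(t-e)$ is a norm from $E_v$ for every root $e$ of $P$ in $F_v$.
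\end{definition}

\begin{lem}\label{pluslemma}
A point of $X(F_v)$ with $P(t)\neq0$ lies in $X(F_v)^+$ if and only if $t-\theta\in F_v^\times N(L_v^\times)$. The set $X(F_v)^+$ is not empty, and it contains all points at which $|t|_v$ is large enough.
\end{lem}

\begin{proof}
Suppose $t-\theta\in\kappa N(L_v^\times)$ with $\kappa\in F_v^\times$. Then $P(t)\in\kappa^3N(E_v^\times)$. By (\ref{eqX}), $c\kappa$ is a norm from $E_v$. So $c(t-\theta)\in N(L_v^\times)$, and the point lies in $X(F_v)^+$.

Conversely, consider the invariants of the quaternion algebra $(a,c(t-\theta))$ over the factors of $K_v$. Their sum is $\inv_v(a,c^3P(t))=0$. At most one factor has degree greater than $1$. So if the invariants vanish on the factors of degree $1$, they all vanish, and $c(t-\theta)\in N(L_v^\times)$.

For $|t|_v$ large we have $t-\theta\in tK_v^{\times2}$. If moreover $t\in cF_v^{\times2}$, then $cP(t)$ is a square, and $t$ comes from a point of $X(F_v)$.
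\end{proof}

Let $v$ be a real place. If $q$ is definite and $p$ has three real roots, then $X(F_v)$ has one compact and one noncompact component, and $X(F_v)^+$ is the part of the noncompact one where $p(t)\neq0$. In all other archimedean cases the only condition is $p(t)\neq0$.

\begin{thm}\label{thmX}
Let $F$ be a number field, $q$ an anisotropic binary quadratic form over $F$, and $p\in F[t]$ a separable cubic. Let $X$ be the surface $q(x,y)=p(t)$. Let $S$ be a finite set of places, and let $\mathcal U$ be a relatively compact open subset of $X(\A_F^S)$. The following conditions are equivalent.

(a) The set $X(F)\cap\mathcal U$ is Zariski dense in $X$.

(b) The coordinate $t$ takes infinitely many values on $X(F)\cap\mathcal U$.

(c) There is a point $\{M_v\}\in X(\A_F)^{\Br(X)}$ above $\mathcal U$ with $M_{v_0}\in X(F_{v_0})^+$ for some $v_0\in S$.

(d) Condition (c) holds with the finite group $B$ in place of $\Br(X)$.
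\end{thm}

\begin{proof}
Clearly (a) implies (b), and (c) implies (d).

Assume (b). Since $F$ is discrete in $\A_F$, the coordinate $t$ is unbounded on $X(F)\cap\mathcal U$ at some $v_0\in S$. By Lemma \ref{pluslemma}, one of these rational points lies in $X(F_{v_0})^+$. This gives (c).

Assume (d). By Proposition \ref{lift}, the point $\{M_v\}$ lifts to $W_\lambda(\A_F)$ for some $(\lambda,\mu)$. By Lemma \ref{pluslemma} we have $\lambda\in F_{v_0}^\times N(L_{v_0}^\times)$. By Lemma \ref{compact} and Theorem \ref{thmW}, strong approximation off $S$ holds for $W_\lambda$. The inverse image of $\mathcal U$ in $W_\lambda(\A_F^S)$ is open and nonempty. It remains so if, at one place outside $S$, we remove the inverse image of any given curve of $X$. It then contains a rational point, and (a) follows.
\end{proof}

\begin{rem}
Take $S=\{v_0\}$ with $v_0$ archimedean. Brauer classes are constant on the connected components of $X(F_{v_0})$. So the theorem gives a positive answer to \cite[Question 1.3]{DW} for quadratic extensions and separable cubic polynomials in one variable.
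\end{rem}

\begin{thm}\label{thmirr}
Let $X$ be as in Theorem \ref{thmX}, and let $S$ be a nonempty finite set of places.

(i) Assume that, for some $v\in S$, either $q$ is isotropic over $F_v$, or $p$ has no root in $F_v$, or $K_v\simeq F_v\times E_v$. Then $X$ satisfies strong approximation with Brauer--Manin obstruction off $S$.

(ii) If $p$ is irreducible over $F$, then $X$ satisfies strong approximation with Brauer--Manin obstruction off $S$.

(iii) If $p$ is irreducible over $F$ and $\disc(p)\disc(q)$ is not a square in $F$, then $X$ satisfies strong approximation off $S$.
\end{thm}

\begin{proof}
(i) In each of the three cases $K_v^\times=F_v^\times N(L_v^\times)$; in the second one this holds because $K_v$ is a field of odd degree over $F_v$. So every $W_\lambda(F_v)$ is noncompact. We conclude by Proposition \ref{lift} and Theorem \ref{thmW}.

(iii) By Proposition \ref{brauer} we have $B=0$. By Lemma \ref{pluslemma}, the sets $X(F_v)^+$ for $v\in S$ are not empty. So condition (d) of Theorem \ref{thmX} holds for every nonempty $\mathcal U$.

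(ii) By (iii) we may assume that $E=F(\sqrt{\disc p})$. Let $v\in S$. If $E_v$ is a field and $p$ has a root in $F_v$, then $K_v\simeq F_v\times E_v$. So (i) always applies.
\end{proof}

\begin{cor}\label{corZ}
Let $q$ be a binary quadratic form over $\Z$ whose discriminant is not a square. Let $p\in\Z[t]$ be a cubic polynomial which is irreducible over $\Q$. Assume that the equation $q(x,y)=p(t)$ has a solution in $\Z_\ell$ for each prime $\ell$.

(i) If $\disc(p)\disc(q)$ is not a square, then the solutions in $\Z$ are Zariski dense, and they are dense in the product of the sets of solutions in $\Z_\ell$.

(ii) If $q=x^2+y^2$, then, whatever the discriminant of $p$, there are infinitely many $t\in\Z$ for which $p(t)$ is a sum of two squares of integers.
\end{cor}

\begin{proof}
Statement (i) follows from Theorem \ref{thmirr} (iii) with $S=\{\infty\}$.

For (ii) take $a=-1$ and $p=cP$. Choose solutions in each $\Z_\ell$ with $p(t_\ell)\neq0$, and a point of $X(\R)^+$ with coordinate $t_\infty$. By Lemma \ref{good}, $t_v-\theta$ is a norm from $L_v$ for almost all $v$. The sum of the invariants of the algebras $(-1,t_v-\theta)$ over all places of the field $K$ is
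$$\sum_v\inv_v(-1,P(t_v))=\sum_v\inv_v(-1,c)=0 .$$
By class field theory there is $\lambda\in K^\times$ with $t_v-\theta\in\lambda N(L_v^\times)$ for all $v$. The variety $W_\lambda$ is geometrically integral, so it has integral points at almost all places. It therefore has an adelic point with $t\in\Z_\ell$ for all $\ell$. Moreover $W_\lambda(\R)$ is noncompact. By Theorem \ref{thmW}, there are infinitely many $t\in\Z$ with $t-\theta\in\lambda N(L^\times)$. For such $t$ we have $(-1,p(t))_v=(-1,p(t_v))_v=0$ for all $v$. So the integer $p(t)$ is a sum of two squares in $\Q$, hence in $\Z$.
\end{proof}

\section{Two examples}\label{examples}

The first example shows that the integral points given by our results cannot in general be obtained from polynomial identities.

\begin{prop}
Let $n$ be an integer prime to $3$, such that $-3n$ is not of the form $k^2(k+1)$ with $k\in\Z$. Let $X$ be the surface over $\Q$ defined by
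$$x^2+y^2=9t^3+3t^2+n .$$

(i) This equation has infinitely many solutions in $\Z$.

(ii) No nonconstant morphism ${\bf A}^1_\Q\to X$ maps a rational point to one of these solutions.
\end{prop}

\begin{proof}
(i) Let $p(t)$ be the right hand side. For $k=3t$ we have $3p(t)=k^3+k^2+3n$, so $p$ is irreducible. If $\ell$ is odd, one of $p(0)=n$ and $p(1)=n+12$ is a unit in $\Z_\ell$, hence a sum of two squares. Since $p'(1)=33$ is odd, $p$ takes on $\Z_2$ every value congruent to $n$ modulo $2$, and in particular one of the values $1$ and $2$. Corollary \ref{corZ} (ii) applies.

(ii) The polynomial $k^3+k^2+3n$ has a root $k\equiv-1\pmod3$ in $\Z_3$. So $p$ has a root $e\in\Q_3$ of valuation $-1$. For $t\in\Z_3$, the element $9(t-e)$ has valuation $1$, and is not a norm from $\Q_3(\sqrt{-1})$.

Let $x(s),y(s),t(s)\in\Q[s]$ define a nonconstant morphism to $X$. Then $t(s)$ is not constant, since the real fibres of $t$ are compact. The polynomial $p(t(s))$ is a norm from $\Q_3(\sqrt{-1})[s]$, and its factor $t(s)-e$ is coprime to the complementary factor. By unique factorization, $9(t(s)-e)$ is the product of a constant $\kappa\in\Q_3^\times$ and a norm. For $|s|_3$ large, the image of $s$ lies in $X(\Q_3)^+$ by Lemma \ref{pluslemma}. So $\kappa$ is a norm. Hence $t(s)\notin\Z_3$ for all $s\in\Q_3$.
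\end{proof}

The second example is a variant of \cite[Example 6.2]{DW}.

\begin{prop}
The only solutions in $\Z$ of
$$x^2+y^2=(4t-9)(4t-1)(4t+1)$$
are $(\pm3,0,0)$ and $(0,\pm3,0)$. In particular, the condition on $M_{v_0}$ in Theorem \ref{thmX} (c) cannot be omitted.
\end{prop}

\begin{proof}
The differences of the three factors are $8$, $2$ and $10$. So no prime congruent to $3$ modulo $4$ divides two of them. At an integral solution, the absolute value of each factor is therefore an odd sum of two squares, and is congruent to $1$ modulo $4$. Hence $4t-1<0<4t+1$, so that $t=0$ and $x^2+y^2=9$. The four solutions are rational points, so they lie in the Brauer--Manin set, but condition (b) of Theorem \ref{thmX} fails for the set of integral adelic points.
\end{proof}

\end{document}
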